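\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newcommand{\Ci}{\mathscr{C}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\la}{\mathsf{a}}
\newcommand{\lb}{\mathsf{b}}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Generic failure of the square-root gap]{Generic failure of the square-root spectral gap in every finite smoothness class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the high-frequency resonances of the extension
\[
f(x,s)=(E(x),\,s+\tau(x)\ \text{mod }1)
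\]
of an expanding circle map $E$. It has been conjectured that their asymptotic radius is generically $\exp(\frac12P(-2\log E'))$, where $P$ is the pressure. For every finite $r\ge2$ we show that this is false for $\Ci^r$ generic $\tau$, when $E$ lies in an open set containing explicit Blaschke products. The same mechanism gives open sets of expanding semiflows whose zeta functions generically have infinitely many poles close to the entropy line. It also shows that the prime geodesic theorem for $\Ci^r$ generic negatively curved surfaces admits no universal power saving.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a $\Ci^2$ map of $\Sone=\R/\Z$ with $E'>1$ and degree $\ell\ge2$, and put $J=\log E'$. A real function $\tau$ on $\Sone$ determines the skew product
\[
f(x,s)=(E(x),\,s+\tau(x)\ \text{mod }1).
\]
On functions $u(x)e^{-i\nu s}$, $\nu\in2\pi\Z$, the Perron--Frobenius operator of $f$ acts by
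\[
\cL_\nu u(x)=\sum_{E(y)=x}e^{\phi(y)+i\nu\tau(y)}u(y)
\]
with $\phi=-J$. We allow any real potential $\phi\in\Ci^1$ and let $\cL_\nu$ act on $\Ci^1$. Its eigenvalues outside the essential spectral radius are the \emph{resonances}. Writing $\spr$ for the spectral radius, set
\[
\gamma(\tau)=\limsup_{\nu\to\infty}\log\spr(\cL_\nu).
\]
The value $\cL_\nu^n1(x)$ is a sum of $\ell^n$ terms. If their phases behaved randomly, its size would be about $e^{nP(2\phi)/2}$, where $P$ is the topological pressure. This suggests the conjecture that
\begin{equation}\label{eq:conj}
\gamma(\tau)=\tfrac12P(2\phi)\quad\text{for generic $\tau$.}
\end{equation}
It is stated by Faure and Weich \cite{FW}; see also \cite{DP} and \cite[Conjecture 2.2]{Naud11}. Its counterpart for flows says that zeta functions generically have only finitely many poles in $\re s>h/2+\ve$, where $h$ is the entropy.

Dolgopyat \cite{Dolgopyat} proved that $\gamma(\tau)<P(\phi)$ under a non-integrability condition. For smooth data and $\phi=-J$, Faure \cite{Faure} proved $\gamma(\tau)\le-\frac12\min J$ under the \emph{partial captivity condition}, which asks that only subexponentially many of the $n$th images of an unstable cone share a direction. When $E$ is linear, this is the value in \eqref{eq:conj}. Nakano, Tsujii and Wittsten \cite{NTW} showed that, for a fixed $\Ci^r$ map $E$ with $r\ge2$, partial captivity holds for $\tau$ in a residual subset of $\Ci^r(\Sone)$. Upper bounds closer to \eqref{eq:conj} are proved in \cite{FW}, and lower bounds not exceeding it in \cite{Naud11,Naud16}. One would like to know whether the genericity theorem of \cite{NTW} extends to the conjectured value itself. It does not.

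\begin{thm}\label{thm:main}
Let $r\ge2$ be an integer and let $\frac{2r^2-1}{2r^2+1}\le b<1$. Let $E$ be the restriction of
\[
z\mapsto z\,\frac{z+b}{1+bz}
\]
to the unit circle, or any $\Ci^r$ map sufficiently $\Ci^1$-close to it, and let $\phi=-J$. Then for $\tau$ in a residual subset of $\Ci^r(\Sone)$, the map $f$ is partially captive and
\[
\gamma(\tau)>\tfrac12P(-2J).
\]
In particular, infinitely many resonances lie outside a circle strictly larger than the conjectured one.
\end{thm}

This comes from a general lower bound. As \cite{FW} deals with open maps, we also allow $E$ to map each of $\ell\ge2$ disjoint closed subintervals of $[0,1]$ onto $[0,1]$, with $E'>1$. All functions are then defined on $[0,1]$. For an ergodic measure $\mu$, let $h(\mu)$ be its entropy and $\chi(\mu)=\int J\,d\mu$. For real $r\ge1$ define
\begin{equation}\label{eq:gammar}
\gamma_r=\sup_{\mu_1,\mu_2}\frac{r\chi(\mu_2)\int\phi\,d\mu_1+\chi(\mu_1)\big(h(\mu_2)+\int\phi\,d\mu_2\big)}{r\chi(\mu_2)+\chi(\mu_1)},
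\end{equation}
the supremum being over pairs of ergodic measures. If $E'$ is constant, then $\gamma_r=(P(\phi)+r\phi_*)/(r+1)$, where $\phi_*=\max_\mu\int\phi\,d\mu$.

\begin{thm}\label{thm:general}
For all $E$, $\phi$ and real $r\ge1$, there is a residual set of $\tau\in\Ci^r$ for which $\gamma(\tau)\ge\gamma_r$. Unless $\phi$ is cohomologous to $b_0+b_1J$ for constants $b_0,b_1$, there is $r_0>1$ such that $\gamma_r>\frac12P(2\phi)$ for $1\le r<r_0$.
\end{thm}

For flows, the discrepancy can be almost the whole conjectured gap. Consider the suspension of $E(x)=\ell x$ under a roof $\tau>0$. Let $h$ be its topological entropy, $\chi_{\max}$ its largest Lyapunov exponent, and $\chi_0$ the exponent of its measure of maximal entropy. Let $\zeta_\tau(s)=\prod_\Gamma(1-e^{-s|\Gamma|})^{-1}$, where $\Gamma$ runs over the prime periodic orbits and $|\Gamma|$ is the period.

\begin{thm}\label{thm:flow}
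Let $r\ge2$ be an integer. For a residual set of positive $\tau\in\Ci^r(\Sone)$, the function $\zeta_\tau$ has poles $s_j$ with $\im s_j\to\infty$ and
\[
\liminf_{j\to\infty}\re s_j\ge\sigma_r(\tau):=\frac{h}{1+r\chi_0/\chi_{\max}}.
\]
For every $\theta<1$, the inequality $\sigma_r>\theta h$ holds on a nonempty open set.
\end{thm}

Tsujii \cite{Tsujii} proved that $\Ci^\infty$ generic roofs have an essential spectral gap of at least $h/(2\lceil\chi_{\max}/h\rceil)$. In the examples of Section \ref{sec:flow} we have $\chi_0\approx h$, so a gap of this order is the best possible for generic roofs in a fixed class $\Ci^r$.

Finally, let $\pi_g(T)$ count the oriented prime closed geodesics of length at most $T$ on a negatively curved surface $(M,g)$. Every smooth $g$ has some power saving in the asymptotics of $\pi_g$ \cite{PS}. In constant curvature, Huber's theorem gives the error $O(e^{3hT/4})$ once finitely many secondary terms are included. The question of such a formula for more general flows is raised in \cite{Tsujii}.

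\begin{thm}\label{thm:geo}
Let $M$ be a closed orientable surface of genus at least two, let $r\ge3$ be an integer and let $\theta<1$. There is a nonempty open set $\mathscr U$ of negatively curved $\Ci^r$ metrics such that, for $g$ in a residual subset of $\mathscr U$, no formula
\begin{equation}\label{eq:huber}
\pi_g(T)=\sum_{j=1}^kb_j\int_1^T\frac{e^{s_jt}}t\,dt+O\big(e^{\theta h(g)T}\big),\qquad b_j,s_j\in\mathbb C,
\end{equation}
is valid.
\end{thm}

The conjecture is usually discussed for smooth data, and our open sets depend on $r$. We do not decide \eqref{eq:conj} for residual subsets of $\Ci^\infty$ or in a measure-theoretic sense, and we prove no upper bound matching $\gamma_r$. Appendix \ref{app:smooth} shows that smoothness and transversality alone do not imply \eqref{eq:conj}.

The proofs use orbits that alternate between two phases. First they follow a fixed word until they have expanded by the factor $\nu$, which erases the effect of their past on the phase. Then they make a free excursion with expansion $\nu^{1/r}$. A $\Ci^r$-small change of $\tau$ can align the phases of all these excursions. The picture is reminiscent of the scarred states of \cite{FNB}. To discard the other orbits we use subharmonicity, in the spirit of Herman \cite{Herman}, together with the M\"obius trick from Harris's proof of the Russo--Dye theorem \cite{Harris}. Changing the lengths of exponentially many geodesics independently goes back to \cite{DJ,Schenck}.

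\section{Proof of Theorems \ref{thm:main} and \ref{thm:general}}

\subsection{Notation}

In the circle case we place a fixed point at $0$. In both cases $E$ then has $\ell$ increasing inverse branches on $[0,1]$, labelled $0,\dots,\ell-1$ from left to right. For a word $\alpha$ of length $n$, let $I(\alpha)$ be the closed interval of points whose itinerary begins with $\alpha$, and let $x_\alpha\in I(\alpha)$ be the corresponding preimage of $x$ under $E^n$. Write $u_n=\sum_{j<n}u\circ E^j$ and $u(\alpha)=\max_{I(\alpha)}u_n$. For $u\in\Ci^1$, the derivative of $x\mapsto u_n(x_\alpha)$ is bounded independently of $\alpha$. Hence $u(\alpha\beta)=u(\alpha)+u(\beta)+O(1)$ and $|I(\alpha)|\asymp e^{-J(\alpha)}$.

For a complex weight $W\in\Ci^1$, put $\cM(W)u(x)=\sum_{E(y)=x}W(y)u(y)$. If $|W|=e^\phi$, then $\spr\cM(W)\le e^{P(\phi)}$, and the essential spectral radius on $\Ci^1$ is at most $e^{P(\phi-J)}$ \cite{GL}. Ruelle's inequality gives $P(\phi-J)\le\phi_*$. Equilibrium states have positive entropy, so $P(\phi)>\phi_*$. Taking a maximizing measure for $\mu_1$ and the equilibrium state for $\mu_2$ in \eqref{eq:gammar}, we get
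\begin{equation}\label{eq:ess}
P(\phi-J)\le\phi_*<\gamma_r.
\end{equation}

\subsection{A difficulty caused by the remaining orbits}

We shall control only a thin set of orbits, and the others might cancel its contribution. We would like to multiply their weights by zero, but a perturbation of $\tau$ changes only phases. The next lemma shows that phases are enough.

\begin{lem}\label{lem:mask}
Let $W\in\Ci^1$, let $s\in\mathbb C\setminus\{0\}$, and let $a$ be a smooth complex function with $\sup|a|<1$. There is $\xi$ with $|\xi|=1$ such that the real function $\psi=2\re\big(s^{-1}\log(1+a\bar\xi)\big)$ satisfies
\[
\spr\cM(We^{s\psi})\ge\spr\cM(Wa).
\]
\end{lem}

\begin{proof}
The family $F_\xi=(\xi+a)\exp\big((s/\bar s)\log(1+\bar a\xi)\big)$ is holomorphic in $\xi$ near the closed unit disc, with values in $\Ci^1$, and $F_0=a$. For $|\xi|=1$ put $v=\log(1+a\bar\xi)$. Then $F_\xi=\xi\exp(v+s\bar v/\bar s)=\xi e^{s\psi}$. The logarithm of the spectral radius of a holomorphic family of operators is subharmonic \cite{Vesentini}. Apply the maximum principle to $\log\spr\cM(WF_\xi)$; the scalar factor $\xi$ does not affect the spectral radius.
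\end{proof}

\subsection{A subshift with a clock}\label{ss:clock}

Fix $\ve>0$ and integers $q,K\ge2$. A \emph{block} is a word of length $q$ that begins with $01$. The \emph{markers} are the words $c_i=1\,0^{q+i}\,1$, $1\le i\le K$. For each $i$, let $\cB_i$ be a nonempty set of words of equal length, each a concatenation of blocks. Let $\Omega$ be the set of words
\[
\omega=c_1\beta_1c_2\beta_2\cdots c_K\beta_K,\qquad\beta_i\in\cB_i,
\]
and let $N$ be their length. Suppose that $\cB_i$ has one element for $i<K_0$, where $K_0\le K$. All $\omega$ then begin with $w=c_1\beta_1\cdots c_{K_0}$. Put
\[
I=I(w),\qquad\Delta=\exp\Big(-\max_i\max_{\beta\in\cB_i}J(\beta)\Big).
\]
Constants in this subsection may depend on $E,\phi,\tau,\ve,q,K$, but not on $\nu$ or the sets $\cB_i$.

\begin{lem}\label{lem:clock}
There is $\eta>0$ with the following property. Let $\nu\ge1$ and $x\in I$. Suppose that $|I|\le\eta\min(\nu^{-1},\Delta)$, and that there are functions $\theta_i:\cB_i\to\R$ with
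\begin{equation}\label{eq:additive}
\nu\tau_N(x_\omega)\equiv\sum_{i=K_0}^K\theta_i(\beta_i)\pmod{2\pi}\qquad\text{for all }\omega\in\Omega.
\end{equation}
Then there is a smooth $a$ with $|a|\le e^{-\ve}$ and $\|a\|_{\Ci^k}\le C_k\Delta^{-k}$ for all $k$, such that
\[
\big(\spr\cM(e^{\phi+i\nu\tau}a)\big)^N\ge\tfrac12G,\qquad G:=e^{-\ve N}\sum_{\omega\in\Omega}e^{\phi_N(x_\omega)}.
\]
\end{lem}

Condition \eqref{eq:additive} is automatic when $K_0=K$.

\begin{proof}
Let $Y_0$ be the set of points whose itinerary is a concatenation of words in $\Omega$. Put $Y_k=E^kY_0$ for $k\in\Z/N\Z$, and $Y=\bigcup_kY_k$. In these itineraries, the runs of $0$ and of $\ell-1$ have bounded length, so $Y$ stays a definite distance from $0$ and $1$. For $y\in Y$, let $v$ be the initial part of its itinerary that ends with the first complete marker. Then $J(v)\le\log(1/\Delta)+C$. By bounded distortion there is $\delta=\Delta/C$ such that
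\begin{equation}\label{eq:sep}
|y'-y|\le\delta\quad\Longrightarrow\quad y'\in\operatorname{int}I(v).
\end{equation}
Runs of more than $q$ zeros occur only in markers, and the length of the run identifies the marker. So \eqref{eq:sep} shows that the sets $Y_k$ are more than $\delta$ apart. If $\beta_i$ with $i\ge K_0$ starts at position $k$, split $Y_k$ further according to the value of $\beta_i$. Again by \eqref{eq:sep}, all the resulting \emph{pieces} of $Y$ are more than $\delta$ apart.

Put $\delta'=\delta/(4\max E')$. Choose $a$ supported in the $\delta'$-neighbourhood of $Y$ and constant on the $\delta'/2$-neighbourhood of each piece. The constant is $e^{-\ve-i\theta_i(\beta_i)}$ on a piece labelled by $\beta_i$, and $e^{-\ve}$ on the other pieces. Mollifying indicator functions gives such an $a$ with the required bounds.

Take $\eta$ so small that $|I|<\delta'/2$. Suppose that $E^Ny'\in I$ and $a(E^jy')\ne0$ for $0\le j<N$. For $0\le j\le N$, the point $E^jy'$ is within $\delta'$ of a unique $Y_{k(j)}$, and $k(N)=0$. The choice of $\delta'$ forces $k(j+1)=k(j)+1$. Thus $k(j)=j$, and \eqref{eq:sep} shows that $y'\in I(\omega)$ for some $\omega\in\Omega$. Conversely, if $y\in I$ and $\omega\in\Omega$, then $E^jy_\omega$ is within $|I|$ of the piece prescribed by $\omega$ and $j$.

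Therefore $A=\cM(e^{\phi+i\nu\tau}a)^N$ satisfies
\[
Au(y)=\sum_{\omega\in\Omega}G_\omega(y)u(y_\omega)\qquad(y\in I),
\]
where $G_\omega(y)=\exp\big(-\ve N+\phi_N(y_\omega)+i\nu\tau_N(y_\omega)-i\nu\tau_N(x_\omega)\big)$. Here $y_\omega\in I$, $G_\omega(x)>0$, $\sum G_\omega(x)=G$ and $|G_\omega'/G_\omega|\le C\nu$. Also $|dy_\omega/dy|\le C|I|\le C\eta$.

Suppose that $|I|\sup_I|u'|\le\frac12|u(x)|$. Then $|u(x_\omega)-u(x)|\le\frac12|u(x)|$, so
\[
|Au(x)|\ge\tfrac12G|u(x)|,\qquad|I|\sup_I|(Au)'|\le C\eta\,G|u(x)|.
\]
For small $\eta$, the function $Au$ satisfies the same assumption as $u$. Starting with $u=1$, we obtain $|A^k1(x)|\ge(G/2)^k$ for all $k$.
\end{proof}

\subsection{Generic perturbations}

\begin{prop}\label{prop:perturb}
Let $r\ge1$, $\gamma<\gamma_r$, $\tau\in\Ci^1$ and $\ve_0>0$. For all sufficiently large real $\nu$ and all complex $s$ with $|s|\ge\nu$, there is a smooth real $\psi$ with
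\[
\|\psi\|_{\Ci^r}<\ve_0,\qquad\spr\cM(e^{\phi+i\nu\tau+s\psi})>e^\gamma.
\]
\end{prop}

\begin{proof}
Choose $\mu_1,\mu_2$ for which the quotient in \eqref{eq:gammar} exceeds $\gamma$. Write $\chi_i=\chi(\mu_i)$ and $v_i=\int\phi\,d\mu_i$. Choose $\kappa\in(0,1/3)$ so small that the numbers
\[
t_1=\frac{1+\kappa}{\chi_1},\qquad t_2=\frac{1-\kappa}{r\chi_2}
\]
satisfy
\begin{equation}\label{eq:rate}
t_1v_1+t_2\big(h(\mu_2)+v_2\big)>\gamma(t_1+t_2).
\end{equation}
Let $K=K_0=\lceil2r\rceil+1$, and let $\ve>0$ be small.

By the theorems of Birkhoff and Shannon--McMillan--Breiman, for large $q$ there are a block $p$ and a set $\cD$ of at least $e^{q(h(\mu_2)-\ve)}$ blocks with the following property. The averages of $(\phi,J)$ are within $\ve$ of $(v_1,\chi_1)$ over $p$, and within $\ve$ of $(v_2,\chi_2)$ over every element of $\cD$. (Take typical words and prefix them with $01$.) For large $q$, the same holds with $2\ve$ for concatenations of these blocks.

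Set
\[
m=\Big\lceil\frac{t_1\log\nu}{(K-1)q}\Big\rceil,\quad n=\Big\lfloor\frac{t_2\log\nu}q\Big\rfloor,\quad\cB_i=\{p^m\}\ (i<K),\quad\cB_K=\cD^n.
\]
Since $(1+\kappa)/(K-1)\le(1-\kappa)/r$, for large $\nu$ we have
\[
|I|\le\nu^{-1-\kappa+O(\ve)},\qquad\Delta\ge\nu^{-(1-\kappa)/r-O(\ve)},
\]
with implied constants independent of $q$. So Lemma \ref{lem:clock} applies if $\ve$ is small. Moreover,
\[
N=(t_1+t_2+o(1))\log\nu,\qquad\log G\ge\big(t_1v_1+t_2(h(\mu_2)+v_2)-O(\ve)\big)\log\nu.
\]
By \eqref{eq:rate}, $\spr\cM(e^{\phi+i\nu\tau}a)>e^\gamma$ for small $\ve$ and large $\nu$. Lemma \ref{lem:mask} now provides $\psi$. Since $|a|\le e^{-\ve}$, we have $\|\psi\|_{\Ci^k}\le C_k|s|^{-1}\Delta^{-k}$ for all integers $k$. Hence
\[
\|\psi\|_{\Ci^r}\le C\nu^{-1}\Delta^{-r}\le C\nu^{-\kappa+O(\ve)},
\]
which tends to zero.
\end{proof}

\subsection{The end of the proof}\label{ss:end}

\begin{proof}[Proof of Theorem \ref{thm:general}]
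For $\phi_*<\gamma<\gamma_r$ and $k\ge1$, consider the set of $\tau\in\Ci^r$ such that $\spr\cL_\nu>e^\gamma$ for some $\nu\in2\pi\Z$ with $\nu\ge k$. It is dense, by Proposition \ref{prop:perturb} with $s=i\nu$. It is open, because by \eqref{eq:ess} the spectral radius is attained at an isolated eigenvalue of finite multiplicity, which persists under perturbation. Intersecting over $k$ and rational $\gamma$ proves the first claim.

For the second, put $\gamma=\frac12P(2\phi)>\phi_*$. The inequality $\gamma_r>\gamma$ is equivalent to
\[
r\,\inf_\mu\frac{\gamma-\int\phi\,d\mu}{\chi(\mu)}<\sup_\mu\frac{h(\mu)+\int\phi\,d\mu-\gamma}{\chi(\mu)}.
\]
The two quotients agree at the equilibrium state $\mu$ of $2\phi$. So the inequality holds for $r$ near $1$, unless $\mu$ attains the infimum, say $b_1$. In that case the fully supported measure $\mu$ minimizes the integral of $\gamma-\phi-b_1J$, with minimum zero. By the Ma\~n\'e lemma (see \cite{Jenkinson}), this function is a continuous coboundary plus a nonnegative continuous function, and the latter must vanish.
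\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite[Theorem 2]{NTW} and Theorem \ref{thm:general}, it suffices to check that $\gamma_r>\frac12P(-2J)$. Both sides depend continuously on $E$ in the $\Ci^1$ topology, by structural stability. So we may assume that $E$ is the Blaschke product.

Put $\epsilon=(1-b)/(1+b)\le1/(2r^2)$. On the circle,
\[
E'=\frac{2+2b\re z}{|z+b|^2}\ge1+\epsilon,
\]
with equality at the fixed point $z=1$. As the Blaschke product fixes the origin, $E$ preserves Lebesgue measure. Thus the values of $1/E'$ at the two preimages of a point add up to $1$. The sum of their squares is at most $(1+\epsilon^2)/(1+\epsilon)^2$. With $\chi_1=\log(1+\epsilon)$, this gives
\[
\tfrac12P(-2J)\le-\chi_1+\epsilon^2/2.
\]
Take for $\mu_1$ the Dirac mass at $z=1$ and for $\mu_2$ Lebesgue measure. Then $h(\mu_2)=\chi(\mu_2)=\log(1+\sqrt{1-b^2})\le2\sqrt\epsilon$. Since $\epsilon/(1+\epsilon)\le\chi_1\le\epsilon$,
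\[
\gamma_r\ge-\chi_1+\frac{\chi_1^2}{r\chi(\mu_2)+\chi_1}\ge-\chi_1+\frac{\epsilon^2}{(1+\epsilon)^2(2r\sqrt\epsilon+\epsilon)}.
\]
The last denominator is at most $(9/8)^2(\sqrt2+1/8)<2$.
\end{proof}

\section{Proof of Theorem \ref{thm:flow}}\label{sec:flow}

For $\re s>0$, the operator $\cM(e^{-s\tau})$ has essential spectral radius less than $1$. In this half-plane $\zeta_\tau$ is meromorphic, and its poles are the points where $1$ is an eigenvalue \cite{Ruelle}. For $\sigma_0,T>0$, let $\mathscr W$ be the set of roofs for which there is a pole with $\re s>\sigma_0$ and $\im s>T$. It is open, by Rouch\'e's theorem for holomorphic Fredholm families. Since $\sigma_r$ is continuous, the first claim follows from Baire's theorem once we show that $\mathscr W$ is dense in $\{\sigma_r>\sigma_0\}$.

Suppose instead that $\sigma_0<\sigma<\sigma_r(\tau)$ and that a small ball around $\tau$ misses $\mathscr W$. Let $\mu$ be the equilibrium state of $-h\tau$. Put $\bar\tau=\int\tau\,d\mu$, and let $\tau_*$ be the least integral of $\tau$ over invariant measures. Then $\tau_*/\bar\tau=\chi_0/\chi_{\max}$. For $\phi=-\sigma\tau$ we have
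\[
(r+1)\gamma_r=P(-\sigma\tau)-r\sigma\tau_*\ge(h-\sigma)\bar\tau-r\sigma\tau_*>0.
\]
Apply Proposition \ref{prop:perturb} to $-\tau$, with $s=-\sigma-i\nu$. For large $\nu$ it gives a roof $\tilde\tau$, in the ball of half the radius, such that $L(s)=\cM(e^{-s\tilde\tau})$ satisfies
\begin{equation}\label{eq:big}
\spr L(\sigma+i\nu)>1.
\end{equation}

We contradict \eqref{eq:big} by adding constants to the roof. Choose $\sigma_1>\sigma+1$, independent of $\nu$, so that $\spr L(s)<e^{-10}$ for $\re s\ge\sigma_1-1$. Put $s_1=\sigma_1+i\nu$. For large $\nu$, the function
\[
\big(1-e^{-st/\nu}L(s)\big)^{-1}=\sum_{k\ge0}R_k(t)(s-s_1)^k
\]
is holomorphic near $\{|s-s_1|\le1,\ |t|\le8\}$. So the subharmonic functions $k^{-1}\log\|R_k(t)\|$ are bounded above by $O(1/k)$ on $|t|\le8$. For real $t$, the roof $\tilde\tau+t/\nu$ is not in $\mathscr W$, so the radius of convergence is at least $\sigma_1-\sigma_0$.

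For non-real $t$, let $H(t)$ be the harmonic measure of $[-8,8]$ in the half-disc containing $t$. By Fatou's lemma, the radius of convergence is at least $(\sigma_1-\sigma_0)^{H(t)}$. This exceeds $\sigma_1-\sigma$ if $|\re t|\le4$ and $|\im t|$ is smaller than a constant independent of $\nu$. Wherever the series converges in the open disc, it inverts $1-e^{-st/\nu}L(s)$, by the identity theorem.

Now take $s\in[\sigma,\sigma_1]+i\nu$ and $t=i\vartheta\nu/s$ with $|\vartheta|\le\pi$. Then $\im t=O(1/\nu)$, so the spectrum of $L(s)$ avoids the unit circle. The Riesz projection for the unit disc is continuous along this segment and is the identity at $s_1$. Hence $\spr L(\sigma+i\nu)<1$, a contradiction.

For the last claim, fix $t\in(0,1)$. Take $t\le\tau\le1$ with $\tau(0)=t$ and $\tau=1$ outside a shrinking neighbourhood of $0$. Then $\tau_*=t$ and $h(\mu)=h\bar\tau\ge\bar\tau\log\ell$. If a weak limit of the measures $\mu$ has mass $m$ at $0$, upper semicontinuity of entropy gives $1-m\ge1-m+mt$. So $m=0$, and therefore $\bar\tau\to1$, $\chi_0/h\to1$ and $\sigma_r/h\to1/(1+rt)$. It remains to take $t$ small. \qed

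\section{Proof of Theorem \ref{thm:geo}}

A change of metric cannot realize an arbitrary function on phase space, so Lemma \ref{lem:mask} is not available. We replace it by an average over a one-parameter family of metrics.

\subsection{The open set}

We may assume $\theta>0$. Fix $\theta<\theta_0<\theta_1<1$, put $K=4r+19$, and choose $\chi$ so large that
\begin{equation}\label{eq:chi}
\theta_0(1+4K/\chi)<\theta_1.
\end{equation}
Choose a hyperbolic metric $g_0$ containing an embedded pair of pants $\Pi$ with three short boundary geodesics. If they are short enough, the number of closed geodesics in $\Pi$ grows with exponent greater than $\theta_1$ \cite{McMullen}.

For any negatively curved metric, take $\Pi$ with geodesic boundary. Cut it along the two orthogeodesics that join the first and second boundary components to the third. The geodesics staying in $\Pi$ form a locally maximal hyperbolic set. Their crossings with the two arcs code them by the bi-infinite reduced words in $\la^{\pm1},\lb^{\pm1}$, and the first boundary geodesic $\Gamma_\la$ corresponds to $\la$. We use $|\Gamma|$ for length.

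By the pigeonhole principle, there are a number $L$ and a set $\cD$ of reduced words of a common length $q$, each beginning with $\la\lb$ and ending with $\la$, such that
\begin{equation}\label{eq:D}
e^{\theta_1L}\le\#\cD\le e^L,\qquad|\Gamma|\le nL\ \text{ if $\Gamma$ is coded by a word in $\cD^n$}.
\end{equation}
Indeed, one modifies boundedly many letters of long closed geodesics, and lengths are additive up to a bounded error per junction. Leaving some slack in $L$, we arrange that \eqref{eq:D} holds for all metrics $\Ci^0$-close to $g_0$.

The geodesics coded by concatenations of words in $\cD$ avoid a collar of $\Gamma_\la$. In this collar $g_0=dy^2+\cosh^2y\,ds^2$. On a very short interval around $y=0$, replace $\cosh y$ by an even positive function $F_1$ with $F_1''>0$ and $F_1''(0)=\chi^2F_1(0)$. The new metric $g_1$ is negatively curved and $\Ci^0$-close to $g_0$, and its curvature along $\Gamma_\la$ is $-\chi^2$. Let $\mathscr U$ be a neighbourhood of $g_1$ so small that, for $g\in\mathscr U$,
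\begin{itemize}
\item $\theta h(g)<\theta_0$ and \eqref{eq:D} holds,
\item the curvature exceeds $-4$ along geodesics coded by words in $\cD$,
\item the logarithm $\lambda_\la$ of the unstable multiplier of $\Gamma_\la$ is at least $\chi|\Gamma_\la|/2$.
\end{itemize}

\subsection{Consequences of a small error term}

Let $\mathscr F_k$ be the set of $g\in\mathscr U$ that satisfy \eqref{eq:huber} with $k$ terms, with $|b_j|,|s_j|\le k$, and with error at most $ke^{\theta_0T}$ for all $T\ge1$. It suffices to prove that each $\mathscr F_k$ is nowhere dense.

Fix a nonnegative $F\in\Ci^\infty_c(-1,1)$ equal to $1$ on $[-2/3,2/3]$. Integration by parts shows that, for $g\in\mathscr F_k$, $T\ge2$, $\nu\ge1$ and every $A$,
\begin{equation}\label{eq:small}
\Big|\sum_{\Gamma\text{ prime}}F(|\Gamma|-T)e^{i\nu|\Gamma|}\Big|\le C\nu e^{\theta_0T}+C_A\nu^{-A}e^{kT}.
\end{equation}
The constants depend only on $k$ and $A$. The left side is continuous in $g$, so \eqref{eq:small} holds on the closure of $\mathscr F_k$. Suppose that this closure has an interior point $g$. We may take $g$ smooth, and from now on constants may depend on it.

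For a reduced word $\omega$, let $J(\omega)$ be the logarithm of the unstable expansion along an orbit segment with itinerary $\omega$. It is defined up to a bounded error. The return map is an area-preserving horseshoe, so bounded distortion gives the following two standard facts (see \cite[Chapter 4]{PT}).
\begin{enumerate}
\item[(i)] Two orbits with itinerary $\omega_-$ just before a crossing and $\omega_+$ just after it are within $C(e^{-J(\omega_-)}+e^{-J(\omega_+)})$ of each other at that crossing.
\item[(ii)] If the forward itinerary of a crossing begins with $\omega$, then so does that of every crossing within distance $C^{-1}e^{-J(\omega)}$.
\end{enumerate}

\subsection{Conformal perturbations}

Let $n$ be large, and set
\[
Q=e^{nL},\qquad\rho=Q^{-4},\qquad\nu=\rho^{-r-4},\qquad m=\lceil2nL/\lambda_\la\rceil.
\]
Use the markers $c_i=\la\lb^{q+i}\la$ and the word $w=c_1\la^mc_2\la^m\cdots\la^mc_K$. Let $Y$ be the set of unit vectors whose geodesics are coded by concatenations of the words $w\alpha$, $\alpha\in\cD^n$. Let $\Gamma_\alpha$ be the closed geodesic coded by $w\alpha$, and let $Z\subset M$ be the union of the $\Gamma_\alpha$. We have $J(\la^m)=2nL+O(1)$ and $J(\alpha)\le2nL+O(1)$, and
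\begin{equation}\label{eq:period}
C^{-1}n\le|\Gamma_\alpha|\le nL(1+4K/\chi)+C.
\end{equation}

By (ii), the argument for \eqref{eq:sep} applies with $\delta=C^{-1}Q^{-2}$. Crossings of $Y$ at different positions in the period are more than $\delta$ apart, and so are crossings at the start of different words $\alpha$. Also $Y$ and the reversed set $-Y$ are $\delta$-separated at crossings, since itineraries in $-Y$ contain no run of $\lb$ longer than $q$.

\begin{lem}\label{lem:tubes}
For large $n$, every complete geodesic that stays within $3\rho$ of $Z$ belongs to $Y\cup-Y$. Each $\Gamma_\alpha$ contains a point at distance more than $2\rho$ from all the other $\Gamma_\beta$.
\end{lem}

\begin{proof}
The set $Z$ is a union of at most $CnQ$ short geodesic arcs. Suppose that a geodesic arc of fixed small length lies within $3\rho$ of a union of some of these arcs. Then it is within $3\rho$ of a single one of them at two times at least $(CnQ)^{-1}$ apart. Hence the tangent vectors of the two arcs, up to sign, come within $CnQ\rho=o(\delta)$ of each other.

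Apply this to the arc of $\Gamma_\alpha$ at the start of the word $\alpha$. Its tangent vectors are at distance at least $\delta/C$ from those of $\pm\Gamma_\beta$, $\beta\ne\alpha$. This proves the second claim.

A geodesic as in the first claim stays within $o(\delta)$ of $Y\cup-Y$ in the unit tangent bundle. By local maximality it stays in $\Pi$. As in the proof of Lemma \ref{lem:clock}, the separation forces it, or its reverse, to pass through the positions of the period in order. By (ii), it then has an itinerary of the required form.
\end{proof}

Using the points in Lemma \ref{lem:tubes}, choose bump functions $u_\alpha\ge0$ with disjoint supports of radius $\rho$, such that
\[
\int_{\Gamma_\beta}u_\alpha=\delta_{\alpha\beta},\qquad\|u_\alpha\|_{\Ci^l}\le C_l\rho^{-1-l}.
\]
Choose $\theta_\alpha\in[0,2\pi)$ with $\nu|\Gamma_\alpha|+\theta_\alpha\in2\pi\Z$, and put $u=\nu^{-1}\sum\theta_\alpha u_\alpha$. Choose also $0\le\varphi\le1$ with $\|\varphi\|_{\Ci^l}\le C_l\rho^{-l}$, equal to $0$ within $\rho$ of $Z$ and to $1$ at distance more than $2\rho$ from $Z$. Define
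\[
g_t=e^{2u_t}g,\qquad u_t=u+t\rho^{r+2}\varphi,\qquad|t|\le1.
\]
Since $\|u_t\|_{\Ci^r}\le C\rho^2$, all these metrics satisfy \eqref{eq:small} when $n$ is large.

For a closed $g$-geodesic $\Gamma$, let $|\Gamma|_t$ be the length of the $g_t$-geodesic homotopic to it. Lemma \ref{lem:length} in Appendix \ref{app:length}, with $\epsilon=\rho^{r+2}$, gives
\begin{equation}\label{eq:phase}
\nu|\Gamma|_t=\nu|\Gamma|+\nu\int_\Gamma u+t\rho^{-2}\int_\Gamma\varphi+R_\Gamma(t),\qquad\|R_\Gamma\|_{\Ci^l}\le C_l|\Gamma|\rho.
\end{equation}

\subsection{The end of the proof}

By \eqref{eq:chi}, we can fix a prime $j$ such that
\begin{equation}\label{eq:j}
4r+16+j\theta_0(1+4K/\chi)<j\theta_1.
\end{equation}
Let $\Gamma\subset Y$ be closed and of length $O(n)$, coded by $w\alpha_1\cdots w\alpha_{j'}$. Cut it at the middle marker of each copy of $w$. That marker has $2r+9$ copies of $\la^m$ on each side. By (i), the segment containing $\alpha_i$ is therefore within $CQ^{-4r-18}=CQ^{-2}/\nu$ of $\Gamma_{\alpha_i}$ at each of its $O(n)$ crossings. It follows that $\varphi=0$ on $\Gamma$, and that
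\[
|\Gamma|+\int_\Gamma u=\sum_i\Big(|\Gamma_{\alpha_i}|+\int_{\Gamma_{\alpha_i}}u\Big)+o(\nu^{-1}).
\]
By \eqref{eq:phase}, $e^{i\nu|\Gamma|_t}=1+o(1)$ uniformly in $t$. The same holds for $-Y$.

Taking $j'=j$ and the $\alpha_i$ not all equal, we obtain at least $(Q^{j\theta_1}-Q)/j$ prime geodesics. By \eqref{eq:period}, there is $T$ with
\[
2\le T\le jnL(1+4K/\chi)+C
\]
such that at least $Q^{j\theta_1}/(Cn)$ of them satisfy $\big||\Gamma|-T\big|\le1/2$. Consider
\[
S=\sum_{\Gamma\text{ prime}}\int F(t)\,F(|\Gamma|_t-T)\,e^{i\nu|\Gamma|_t}\,dt.
\]
Only geodesics with $|\Gamma|\le T+2$ contribute, and there are at most $e^{Cn}$ of them. Those in $Y\cup-Y$ contribute at least $Q^{j\theta_1}/(Cn)$ to $\re S$.

By Lemma \ref{lem:tubes}, any other $\Gamma$ has $\int_\Gamma\varphi\ge\rho$. By \eqref{eq:phase}, its term is the Fourier transform, at a frequency at least $\rho^{-1}$, of a function supported in $[-1,1]$ with bounded derivatives of every order. So the term is $O_A(\rho^A)$ for all $A$, and the sum of all such terms is $o(1)$. Thus $|S|\ge Q^{j\theta_1}/(Cn)$.

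On the other hand, \eqref{eq:small} with large $A$ gives
\[
|S|\le CQ^{4r+16+j\theta_0(1+4K/\chi)}.
\]
For large $n$ this contradicts \eqref{eq:j}. \qed

\appendix

\section{A smooth example}\label{app:smooth}

Let $E(x)=3x$ on $[0,1/3]$ and $E(x)=3x-2$ on $[2/3,1]$. Let $\tau_0$ be a smooth function equal to $0$ and to $x$ on these two intervals, respectively. The slope $\sum_k3^{-k}\tau_0'(x_{-k})$ along a backward orbit with symbols $\alpha_k\in\{0,1\}$ is $\sum_k\alpha_k3^{-k}$. So distinct backward orbits have distinct slopes, and no tangencies occur.

\begin{prop}
For every $\phi\in\Ci^1$ there is $\tau\in\Ci^\infty$ such that all derivatives of $\tau-\tau_0$ of positive order vanish on the Cantor set, and $\gamma(\tau)\ge\frac12(P(\phi)+\phi_*)$. This exceeds $\frac12P(2\phi)$ unless $\phi$ is cohomologous to a constant.
\end{prop}

\begin{proof}
The stated bound equals $\gamma_1$, so the last claim is part of Theorem \ref{thm:general}. Let $\mathscr H$ consist of the smooth functions that are constant on each cylinder of some generation. We run the Baire argument of Subsection \ref{ss:end} in $\tau_0+\overline{\mathscr H}$, with the $\Ci^\infty$ topology. Only density needs a new proof.

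Let $\tau-\tau_0\in\mathscr H$ have generation $k_0$. Choose $p$ and $\cD$ as in Proposition \ref{prop:perturb}, with $q\ge k_0$, for a maximizing measure and the equilibrium state of $\phi$. Use $2K$ markers and $K_0=K+1$, where $K$ is large. Take
\[
\cB_i=\{p^{m+\lceil\sqrt m\rceil}\}\quad(i\le K),\qquad\cB_i=\cD^m\quad(i>K).
\]
Let $n=N-|w|$ and $\nu=2\pi3^n$. As $m\to\infty$, we have $\nu|I|\to0$ and $\Delta\ge\nu^{-2/K}$.

Take $x\in I$ in the Cantor set, and let $\omega_1,\omega_2,\dots$ be the itinerary of $x_\omega$. Then
\[
\nu(\tau_0)_N(x_\omega)=4\pi\sum_{i\le N}\sum_{j\ge i}\omega_i\omega_j3^{n-(j-i+1)}.
\]
The variable letters lie in a window of length $n$. So the terms involving two of them are multiples of $2\pi$, and the rest is affine in those letters. Each value of $\tau-\tau_0$ along the orbit depends on at most one $\beta_i$, as markers are longer than $k_0$. Hence \eqref{eq:additive} holds.

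In the proof of Lemma \ref{lem:clock} we may here take $a$ constant on the cylinders of a generation whose length is comparable to $\delta'$ and below $\delta'/2$, and zero on those that miss $Y$. The transitions are made in the gaps. Lemma \ref{lem:mask} then gives $\psi\in\mathscr H$ with $\|\psi\|_{\Ci^k}\le C_k\nu^{-1+2k/K}$. For the roof $\tau+\psi$,
\[
\log\spr\cL_\nu\ge\tfrac12(P(\phi)+\phi_*)-O(\ve).
\]
As $K$ is arbitrary, density follows.
\end{proof}

\section{Lengths under conformal perturbations}\label{app:length}

\begin{lem}\label{lem:length}
Let $g$ be a smooth negatively curved metric on $M$. Let $u_t$, $|t|\le1$, be affine in $t$, with $\|u_t\|_{\Ci^l}\le C_l\epsilon\rho^{-l}$ for all $l$, where $\epsilon\le\rho^3$ and $\rho$ is small. Let $|\Gamma|_t$ be the length of the $e^{2u_t}g$-geodesic homotopic to a closed $g$-geodesic $\Gamma$. Then, for all $l$ and uniformly in $\Gamma$,
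\[
\Big|\partial_t^l\Big(|\Gamma|_t-|\Gamma|-\int_\Gamma u_t\Big)\Big|\le C_l'|\Gamma|\epsilon^2\rho^{-2}.
\]
\end{lem}

\begin{proof}
In Fermi coordinates along $\Gamma$ we have $g=dy^2+B(s,y)^2ds^2$, with $B=1+O(y^2)$ and uniform bounds on all derivatives. The new length of a periodic graph $y=y(s)$ is
\begin{equation}\label{eq:graph}
\int e^{u_t(s,y)}\sqrt{B(s,y)^2+y'^2}\,ds.
\end{equation}
Its Euler--Lagrange equation has the form
\[
y''+\mathsf K(s)y=N_0(s,y,y')+\sum_{i=1,2}N_i(s,y,y')\,\partial_iu_t(s,y).
\]
Here $\mathsf K<0$ is the curvature along $\Gamma$, the $N_i$ are smooth, and $N_0$ vanishes to second order at $y=y'=0$. By the maximum principle, $(\partial_s^2+\mathsf K)^{-1}:\Ci^0\to\Ci^2$ is bounded on periodic functions, uniformly in $\Gamma$.

With $y=\rho v$, the equation becomes $v=\mathcal N(v)+\mathcal G(v,t)$ on the unit ball of $\Ci^2$. We have $\mathcal N(0)=0$, and all derivatives of $\mathcal N$ are $O(\rho)$. The map $\mathcal G$ and all its derivatives are $O(\epsilon\rho^{-2})$. The contraction principle gives a smooth family of solutions $v_t$. Differentiating the equation gives $\|\partial_t^lv_t\|_{\Ci^2}=O(\epsilon\rho^{-2})$ for every $l\ge0$.

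The new metric is negatively curved, so this graph is its unique closed geodesic in the class of $\Gamma$. Each of the quantities
\[
u_t(s,\rho v_t)-u_t(s,0),\qquad e^{u_t(s,\rho v_t)}-1-u_t(s,\rho v_t),\qquad\sqrt{B^2+\rho^2v_t'^2}-1
\]
is $O(\epsilon^2\rho^{-2})$, together with all its $t$-derivatives. Inserting this in \eqref{eq:graph} proves the lemma.
\end{proof}

\end{document}
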